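\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}

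\title{Stochastic comparisons for the stochastic heat equation:\\ non-Lipschitz coefficients and the role of convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-2em}
\begin{center}
\begin{minipage}{5in}
\footnotesize \textbf{Abstract:}
We compare the laws of weak solutions to
\[
\left(\frac{\partial}{\partial t}-\frac12\Delta\right)u(t,x)=\rho(u(t,x))\,\dot M(t,x)+\psi(x)
\]
with rough initial data, over directionally convex functions of finitely many space-time points. For space-time white noise, we extend the comparison theorem of Chen and Kim far beyond Lipschitz coefficients. One of the two coefficients may be merely measurable, and the other may be, for example, monotone, or continuous and positive. Uniqueness in law follows for every continuous $\rho>0$ of linear growth, and for nonnegative solutions when $\rho(u)=u^\gamma$ with any $\gamma\in(0,1]$. The range $\gamma<1/2$ answers a question of Burdzy, Mueller and Perkins. For colored noise, we show that the comparison theorems of Chen and Kim are false as stated. We prove them, in a stronger form and under Dalang's condition, when a convex function separates the two coefficients. For comparison with respect to the noise, convexity is also necessary.
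\end{minipage}
\end{center}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}\label{S:Intro}

This paper concerns the comparison in law of solutions to the stochastic heat equation
\begin{equation}\label{E:SHE}
\begin{cases}
\displaystyle\left(\frac{\partial}{\partial t}-\frac12\Delta\right)u(t,x)=\rho(u(t,x))\,\dot M(t,x)+\psi(x),& t>0,\ x\in\R^d,\\
u(0,\cdot)=\mu .
\end{cases}
\end{equation}
The solution takes values in a closed, possibly unbounded, interval $I$ with nonempty interior. All diffusion coefficients are Borel functions on $I$ of at most linear growth. The source $\psi$ is a bounded Borel function, and the initial datum is {\em rough}, that is, a signed measure with
\begin{equation}\label{E:rough}
\int_{\R^d}e^{-a|x|^2}|\mu|(\ud x)<\infty\qquad\text{for all }a>0.
\end{equation}
The Gaussian noise $\dot M$ has covariance $\delta_0(t-s)f(x-y)$. Every {\em correlation} $f$ below is a nonzero, nonnegative and nonnegative definite measure whose Fourier transform satisfies Dalang's condition \cite{Dalang99},
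\begin{equation}\label{E:Dalang}
\int_{\R^d}\frac{\hat f(\ud\xi)}{1+|\xi|^2}<\infty .
\end{equation}
By {\em white noise} we mean the case $d=1$, $f=\delta_0$. Let $G(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/(2t)}$ and
\[
J_\mu(t,x)=\int G(t,x-y)\mu(\ud y),\qquad
J_{\mu,\psi}(t,x)=J_\mu(t,x)+\int_0^t\!\!\int G(s,x-y)\psi(y)\,\ud y\,\ud s.
\]
Equation \eqref{E:SHE} stands for
\[
u(t,x)=J_{\mu,\psi}(t,x)+\int_0^t\!\!\int G(t-s,x-y)\rho(u(s,y))M(\ud s,\ud y).
\]
Solutions are weak in the probabilistic sense, so each may have its own probability space and noise; see Definition \ref{D:Solution}.

\bigskip
Chen and Kim \cite{CK20} take $\psi=0$, $\mu\ge0$ and Lipschitz coefficients that vanish at zero. They consider two solutions $u_1,u_2$ with the same initial datum in two situations:
\begin{enumerate}[(S-1)]
\item the correlations agree, and $\rho_1\ge\rho_2\ge0$;
\item the coefficients agree, and $f_1\ge f_2$.
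\end{enumerate}
Their main results \cite[Theorems 1.5 and 1.6]{CK20} assert that $\E\Phi(u_1)\ge\E\Phi(u_2)$ in both cases. Here $\Phi$ is either a $C^2$ function, with nonnegative second partial derivatives, of finitely many values at one time, or a product over several times of monotone functions of this kind.

For white noise we remove the Lipschitz condition, the condition $\rho(0)=0$, the sign of $\mu$, and the product form, monotonicity and smoothness of $\Phi$. For colored noise the assertions of \cite{CK20} have to be corrected first, since both fail already for $\Phi(u)=u(t,x)u(t,y)$. We prove the same extension under a convexity condition, which in (S-2) is exactly what is needed.

Here are some consequences of the theorems in Section \ref{S:Main}. In them $(t_\ell,x_\ell)$, $1\le\ell\le m$, are arbitrary points of $(0,\infty)\times\R^d$.
\begin{enumerate}[(E-1)]
\item For nonnegative solutions and $k_\ell\in\mathbb N$,
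\[
\E\prod_{\ell}u_1(t_\ell,x_\ell)^{k_\ell}\ge\E\prod_{\ell}u_2(t_\ell,x_\ell)^{k_\ell}.
\]
\item For $c_\ell\ge0$ and every convex $h$ of polynomial growth,
\[
\E\, h\Big(\sum_\ell c_\ell u_1(t_\ell,x_\ell)\Big)\ge\E\, h\Big(\sum_\ell c_\ell u_2(t_\ell,x_\ell)\Big).
\]
\item For nonnegative solutions,
$\bbP\{u_1(t_\ell,x_\ell)=0\ \forall\ell\}\ge\bbP\{u_2(t_\ell,x_\ell)=0\ \forall\ell\}$.
\end{enumerate}
Without the Lipschitz condition, the case $\rho_1=\rho_2$ is no longer trivial, and it gives a consequence of a different kind.
\begin{enumerate}
\item[(E-4)] For white noise, \eqref{E:SHE} has at most one solution in law if $\rho$ is continuous and strictly positive on $\R$. The same holds if $I=[0,\infty)$ and $\rho(u)=u^\gamma$ with $0<\gamma\le1$, and if $I=[0,1]$ and $\rho(u)=u^{\gamma}(1-u)^{\gamma'}$ with $\gamma,\gamma'>0$.
\end{enumerate}

Comparison theorems of this type go back to Cox, Fleischmann and Greven \cite{CFG96}, who treated interacting diffusions driven by independent Brownian motions. Joseph, Khoshnevisan and Mueller \cite{JKM17} carried the moment comparison over to white noise, and Foondun, Joseph and Li \cite{FJL18} considered Riesz kernels. Comparing an arbitrary semimartingale with a diffusion is an idea of Hajek \cite{Hajek85}; see \cite{BR07} for its formulation through the backward equation. Jourdain and Pag\`es \cite{JP23} obtained the directionally convex order jointly in time for one-dimensional SDEs.

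For white noise and $\rho(u)=u^\gamma$, uniqueness in law of nonnegative solutions is classical when $\gamma=1/2$, and Mytnik \cite{Mytnik98} proved it by duality for $1/2<\gamma<1$. For $\gamma<1/2$, Burdzy, Mueller and Perkins showed that pathwise uniqueness fails in the presence of a source, and they left uniqueness in law open \cite[Theorem 2 and Remark 2]{BMP10}. Mytnik and Perkins \cite{MP11} proved pathwise uniqueness for H\"older exponents above $3/4$. Han \cite{Han26} recently proved uniqueness in law on the torus for uniformly nondegenerate coefficients of any positive H\"older order.

The closest work is that of Li, Xiong and Yang \cite{LXY26}. They prove uniqueness in law for the coefficient $\sqrt{u\,b(x,u)}$, with $b$ bounded, continuous, strictly positive and locally Lipschitz in $x$, and with initial data in $C_b\cap L^1$. They compare joint Laplace transforms and single-time cylinder functions of an arbitrary weak solution with those of smooth reference equations. They then close the gap between the two bounds using parabolic scaling, $L^1$ contraction and localization. Our proof for white noise has the same outline, and the use of scaling for this purpose is due to them.

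Their comparison theorem requires $\rho(u)^2\le Cu$, which excludes both $u^\gamma$ with $\gamma<1/2$ and all nondegenerate coefficients. Two further ingredients take us to those cases. First, we freeze the ratio, or the difference, of the two coefficients along the given solution. This turns a weak solution into the solution of a Lipschitz equation, so that no derivative estimates uniform in the lattice spacing are needed. Second, we use an affine change of the value of the solution to move it away from the zeros of $\rho$. We do not treat the dependence on $x$ in \cite{LXY26}, nor the torus and the nonlinear drifts in \cite{Han26}.

\subsection{Statement of the main results}\label{S:Main}

\begin{definition}\label{D:dcx}
A continuous function $\Phi:I^m\to\R$ is {\em directionally convex} if
\begin{equation}\label{E:dcx}
\Phi(z+ae_i+be_j)-\Phi(z+ae_i)-\Phi(z+be_j)+\Phi(z)\ge0
\end{equation}
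for all $i,j$, including $i=j$, and all $a,b\ge0$ and $z$ such that the four points lie in $I^m$. For $I$-valued random fields with finite moments, we write $v\preceq v'$ if
\[
\E\,\Phi\big(v(t_1,x_1),\dots,v(t_m,x_m)\big)\le\E\,\Phi\big(v'(t_1,x_1),\dots,v'(t_m,x_m)\big)
\]
for all $m$, all $(t_\ell,x_\ell)\in(0,\infty)\times\R^d$, and all directionally convex $\Phi$ of polynomial growth.
\end{definition}

For smooth $\Phi$, condition \eqref{E:dcx} says that all second partial derivatives are nonnegative. By the product rule, every test function in \cite[Theorems 1.5 and 1.6]{CK20} is allowed here.

\begin{definition}\label{D:Adm}
A function $\rho:I\to[0,\infty)$ is {\em admissible} if the following holds for all $\epsilon\in(0,1/4)$ and $R>0$. There are an affine map $\phi(a)=\alpha a+\beta$ with $|\alpha-1|+|\beta|\le\epsilon$ and a Lipschitz function $\kappa:\R\to[0,\infty)$ such that
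\begin{equation}\label{E:Adm}
\kappa\le\rho\ \text{ on }I,\qquad (1-\epsilon)\rho\le\kappa\circ\phi\ \text{ on }I\cap[-R,R].
\end{equation}
\end{definition}

\begin{proposition}\label{P:Adm}
A function $\rho:I\to[0,\infty)$ is admissible in each of the following cases.
\begin{enumerate}[(i)]
\item $\rho$ is locally Lipschitz.
\item $\rho$ is nondecreasing, not necessarily continuous, and $I$ is unbounded above.
\item $\rho$ is continuous on $I$ and strictly positive in its interior, and at each finite endpoint $a_*$,
\begin{equation}\label{E:endpoint}
\lim_{a\to a_*}\frac{\max\{\rho(b):\ b\text{ between }a_*\text{ and }a\}}{\rho(a)}=1.
\end{equation}
\end{enumerate}
\end{proposition}

Condition \eqref{E:endpoint} is void when $I=\R$. It holds whenever $\rho$ is asymptotic at $a_*$ to a nondecreasing function of $|a-a_*|$, such as $C|a-a_*|^\gamma$ with $\gamma\ge0$.

\begin{theorem}[Comparison for white noise]\label{T:White}
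Let $d=1$ and $f=\delta_0$. Let $u_1$ and $u_2$ be any $I$-valued solutions to \eqref{E:SHE} with the same data $(\mu,\psi)$ and with coefficients $\rho_1$ and $\rho_2$. If there is an admissible $\rho$ such that
\[
|\rho_2|\le\rho\le|\rho_1|\quad\text{on }I,
\]
then $u_2\preceq u_1$.
\end{theorem}

In particular, it is enough that $|\rho_2|\le|\rho_1|$ and that one of these two functions is admissible.

\begin{corollary}[Uniqueness in law]\label{C:Unique}
Let $d=1$ and $f=\delta_0$, and let $|\rho|$ be admissible. Then all $I$-valued solutions to \eqref{E:SHE} with given data $(\mu,\psi)$ have the same law.
\end{corollary}

Continuity alone cannot replace admissibility. For $I=\R$ and $\rho(u)=|u|^\gamma$ with $0<\gamma<3/4$, uniqueness in law fails \cite{BMP10,MMP14}, and therefore so does the conclusion of Theorem \ref{T:White}.

We turn to general correlations, where (S-1) and (S-2) can be treated together.

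\begin{theorem}[Comparison for colored noise]\label{T:Color}
Let $d\ge1$. For $i=1,2$, let $u_i$ be any $I$-valued solution to \eqref{E:SHE} with data $(\mu,\psi)$, coefficient $\rho_i$ and correlation $f_i$. Suppose that $f_2\le f_1$ and that there is a convex Lipschitz function $\kappa$ on $I$ such that
\[
|\rho_2|\le\kappa\le\rho_1\quad\text{on }I.
\]
Then $u_2\preceq u_1$.
\end{theorem}

Taking $\kappa(u)=\lambda u$ on $[0,\infty)$ shows that comparisons with the parabolic Anderson model, from above or below, are valid. The next theorem shows that convexity cannot be dropped.

\begin{theorem}[Counterexamples]\label{T:Counter}
Let $d\ge1$, $I=[0,\infty)$ and $\psi=0$. In each of the following cases, the remaining objects and a point $(t,x_0)$ can be chosen so that
\begin{equation}\label{E:Counter}
\E[u_1(t,0)u_1(t,x_0)]<\E[u_2(t,0)u_2(t,x_0)].
\end{equation}
\begin{enumerate}[(1)]
\item In {\rm(S-1)}, the correlation is any given continuous function $f$. The coefficients $\rho_1\ge\rho_2\ge0$ can be taken Lipschitz and vanishing at zero, and the initial function smooth, bounded and positive.
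\item In {\rm(S-2)}, the coefficient is any given Lipschitz $\rho\ge0$ with $\rho(0)=0$ that is not convex. The correlations $f_1\ge f_2$ can be taken smooth and bounded, and the initial function a positive constant.
\end{enumerate}
\end{theorem}

Thus \cite[Theorems 1.5 and 1.6]{CK20} do not hold in the stated generality; Remark \ref{R:Gap} locates the step that fails. For a Lipschitz $\rho\ge0$ with $\rho(0)=0$, comparison in (S-2) holds for all correlations and initial data {\em if and only if} $\rho$ is convex. Part (1) does not cover unbounded correlations, and in particular it does not decide the statement for Riesz kernels in \cite{FJL18}.

\bigskip
{\bf\noindent Interacting diffusions. }
Both comparison theorems rest on a result for the system
\begin{equation}\label{E:SDE}
\ud X_i(t)=\big((AX(t))_i+b_i\big)\ud t+\kappa_i(t,X_i(t))\,\ud B_i(t),\qquad i\in\Lambda,
\end{equation}
with a deterministic initial value.

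\begin{assumption}\label{A:SDE}
\begin{enumerate}[(i)]
\item $\Lambda$ is finite, $b\in\R^\Lambda$, and the off-diagonal entries of $A$ are nonnegative.
\item $B$ is a Brownian motion whose covariance matrix $\Gamma$ has nonnegative entries.
\item Each $\kappa_i(t,\cdot)$ is smooth and nonnegative, with compactly supported second derivative. It is piecewise constant in $t$, with finitely many jumps.
\item Either $\Gamma$ is diagonal, or every $\kappa_i(t,\cdot)$ is convex.
\end{enumerate}
\end{assumption}

Let $\calD$ be the class of smooth directionally convex functions on a Euclidean space whose derivatives of every positive order are bounded.

\begin{theorem}\label{T:SDE}
Under Assumption \ref{A:SDE}, let $Y(t)=X(0)+\int_0^t(AY(s)+b)\,\ud s+Z(t)$, where $Z$ is a continuous square-integrable martingale with $Z(0)=0$. Suppose that
\begin{equation}\label{E:bracket}
\ud\langle Z_i,Z_j\rangle_t\le\Gamma_{ij}\,\kappa_i(t,Y_i(t))\,\kappa_j(t,Y_j(t))\,\ud t\qquad\text{for all }i,j\in\Lambda.
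\end{equation}
Then $\E\Phi(Y(t_1),\dots,Y(t_m))\le\E\Phi(X(t_1),\dots,X(t_m))$ for all $\Phi\in\calD$ and $0<t_1<\dots<t_m$. If all the inequalities \eqref{E:bracket} are reversed, so is the conclusion.
\end{theorem}

\subsection{Outline of the paper}
Section \ref{S:Prelim} fixes the notion of solution and collects the basic estimates. In Section \ref{S:Approx} we approximate equations with random Lipschitz coefficients by finite systems, and deduce Theorems \ref{T:White} and \ref{T:Color} and Corollary \ref{C:Unique} from Theorem \ref{T:SDE}. The latter is proved in Section \ref{S:SDE}. Section \ref{S:Ex} contains the proofs of Proposition \ref{P:Adm} and Theorem \ref{T:Counter}, and the application to the equation of \cite{BMP10}.

\section{Definitions, notation and preliminary estimates}\label{S:Prelim}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $p\ge2$, and $D_i$ for $\partial/\partial x_i$. Put
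\[
\langle h,h'\rangle_f=\int f(\ud z)\int h(y)h'(y+z)\,\ud y,\qquad |h|_f^2=\langle|h|,|h|\rangle_f .
\]
The seminorm $|\cdot|_f$ is monotone in $|h|$ because $f\ge0$. By \eqref{E:Dalang}, the function
\[
k(t)=\int G(t,z)f(\ud z)=(2\pi)^{-d}\int e^{-t|\xi|^2/2}\hat f(\ud\xi)
\]
is nonincreasing and integrable near zero. Moreover $|G(t,\cdot-z)|_f^2=k(2t)$ for all $z$.

A noise with correlation $f$ is a martingale measure $M$, on a filtered probability space satisfying the usual conditions, such that the $M_t(h)$ are Brownian motions in that filtration with covariations $t\langle h,h'\rangle_f$. Stochastic integrals are those of \cite{Walsh,Dalang99}. The Burkholder--Davis--Gundy and Minkowski inequalities give
\begin{equation}\label{E:BDG}
\Big\|\int_0^t\!\!\int X(s,y)M(\ud s,\ud y)\Big\|_p^2\le c_p\int_0^t\big|\,\|X(s,\cdot)\|_p\big|_f^2\,\ud s,\qquad c_2=1.
\end{equation}
We abbreviate $\calI X(t,x)=\int_0^t\int G(t-s,x-y)X(s,y)M(\ud s,\ud y)$.

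\begin{definition}\label{D:Solution}
A {\em weight} is a function $J_\nu$, where $\nu$ satisfies \eqref{E:rough} and dominates Lebesgue measure. A predictable field $X$ is {\em tame} if for some weight
\[
\sup_{0<t\le T,\ x\in\R^d}\|X(t,x)\|_p/J_\nu(t,x)<\infty\qquad\text{for all }T>0,\ p\ge2.
\]
An {\em It\^o field} with data $(\mu,\psi)$ and integrand $\sigma$ is a predictable version of $J_{\mu,\psi}+\calI\sigma$, where $\sigma$ is tame. A {\em solution} to \eqref{E:SHE} is an $I$-valued It\^o field $u$ with integrand $\rho(u)$. For white noise we also ask, as is customary, that $u$ be continuous on $(0,\infty)\times\R$.
\end{definition}

Remark \ref{R:Ctem} below shows that this covers the usual solution classes.

The following estimate is the standard tool for rough data; compare \cite{CH19}. For $0<s<t$,
\[
G(t-s,x-y)G(s,y-z)=G(t,x-z)\,G\Big(\frac{s(t-s)}t,\ y-z-\frac st(x-z)\Big).
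\]
Integrate against $\nu(\ud z)$, and use Minkowski's inequality and $2s(t-s)/t\ge s\wedge(t-s)$. This gives
\begin{equation}\label{E:bridge}
|G(t-s,x-\cdot)J_\nu(s,\cdot)|_f^2\le J_\nu(t,x)^2\,k\big(s\wedge(t-s)\big).
\end{equation}
For a nonnegative function $e$ on $(0,T]\times\R^d$, set
\[
\calT e(t,x)=\Big(\int_0^t|G(t-s,x-\cdot)e(s,\cdot)|_f^2\,\ud s\Big)^{1/2},\qquad
\calN_\lambda(e)=\sup_{t\le T,\,x}\frac{\exp(-\lambda t)\,e(t,x)}{J_\nu(t,x)} .
\]
The operator $\calT$ is monotone and sublinear, and $\|\calI X\|_p\le\sqrt{c_p}\,\calT\|X\|_p$. By \eqref{E:bridge},
\begin{equation}\label{E:contract}
\calN_\lambda(\calT e)^2\le2\,\calN_\lambda(e)^2\int_0^T\exp(-2\lambda s)k(s)\,\ud s .
\end{equation}
The last integral does not depend on $\nu$ and tends to zero as $\lambda\to\infty$.

A {\em random coefficient} is a function $g(t,x,a,\omega)$ that is predictable for each $a\in\R$, is Lipschitz in $a$ with a deterministic constant, and is tame at $a=0$. We write $g(v)$ for the field $g(t,x,v(t,x))$.

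\begin{lemma}\label{L:Basic}
\begin{enumerate}[(1)]
\item Every It\^o field is tame, and is continuous from $(0,\infty)\times\R^d$ to $L^2(\Omega)$.
\item For every random coefficient $g$, the equation $v=J_{\mu,\psi}+\calI g(v)$ has a tame solution, unique up to modification.
\item Let $v$ be an It\^o field with data $(\mu,\psi)$ and integrand $\sigma$, and let $J_\nu$ be a weight. Suppose that $|\mu|\le L\nu$, $|\psi|\le L$ and $\|\sigma\|_p\le L(J_\nu+\|v\|_p)$ for $t\le T$. Then $\|v\|_p\le CJ_\nu$ for $t\le T$, where $C$ depends only on $L,T,p$ and $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tameness in (1) follows from \eqref{E:contract}. For continuity, fix a small $r>0$ and let $(t',x')\to(t,x)$. By \eqref{E:bridge}, the part of $\calI\sigma(t',x')$ coming from $s>t-r$ has second moment at most $C\int_0^{2r}k$. The part coming from $s\le t-r$ converges in $L^2(\Omega)$ by dominated convergence, since there $G(t'-s,x'-y)\le C_rG(2t-s,x-y)$. Now let $r\to0$.

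Part (2) follows from \eqref{E:contract} by Picard iteration.

In (3), the function $e=\|v\|_p$ satisfies $e\le C_1J_\nu+C_1\calT e$. Hence
\[
e\le C_1\sum_{j<n}(C_1\calT)^jJ_\nu+(C_1\calT)^ne .
\]
Choose $\lambda$ so that $C_1\calT$ contracts $\calN_\lambda$ by the factor $1/2$ for every weight. The sum is then at most $2\exp(\lambda T)J_\nu$. The last term tends to zero, because $e$ is bounded by a multiple of some weight.
\end{proof}

\begin{remark}\label{R:Ctem}
For white noise one often works with continuous solutions on $[0,\infty)\times\R$ whose paths are continuous in the norm $\sup_xe^{-|x|}|u(t,x)|$. This includes the $C_{tem}$- and $C_{rap}$-valued solutions of \cite{Shiga,MP11,BMP10}, which satisfy the mild equation by \cite[Theorem 2.1]{Shiga}. All these solutions are tame. Indeed, stop the integrand when the norm reaches $n$. The resulting It\^o field satisfies the hypothesis of Lemma \ref{L:Basic}(3) with $L$ independent of $n$, and Fatou's lemma applies.
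\end{remark}

\begin{lemma}\label{L:Stable}
Let $v=H+\calI g(v)$ and $v_n=H_n+\calI g_n(v_n)$ on $(0,T]\times\R^d$, where the random coefficients $g,g_n$ have a common Lipschitz constant $L$. Suppose that $\|v\|_2$, $\|v_n\|_2$, $\|g(0)\|_2$ and $\|g_n(0)\|_2$ are bounded by one weight. If $H_n\to H$ and $g_n(v)\to g(v)$ in $L^2(\Omega)$ at every point, then $v_n\to v$ in $L^2(\Omega)$ at every point.
\end{lemma}

\begin{proof}
The functions $e_n=\|v_n-v\|_2$ satisfy
\[
e_n\le\|H_n-H\|_2+\calT\|g_n(v)-g(v)\|_2+L\calT e_n .
\]
By \eqref{E:bridge}, we may use dominated convergence and the reverse Fatou lemma. Hence $e=\limsup e_n$ satisfies $e\le L\calT e$. Since $\calN_\lambda(e)<\infty$, \eqref{E:contract} with large $\lambda$ gives $e=0$.
\end{proof}

\begin{lemma}\label{L:Test}
Let $V,V'$ be $I^m$-valued random vectors with finite moments of all orders. If $\E\Phi(V)\le\E\Phi(V')$ for all $\Phi\in\calD$, then the same holds for every directionally convex $\Phi$ on $I^m$ of polynomial growth.
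\end{lemma}

\begin{proof}
Let $o$ be an interior point of $I^m$. For $0<r<1$, the function $\Phi(o+r(z-o))$ is directionally convex on a uniform neighborhood of $I^m$, and can be mollified. By dominated convergence we may therefore assume that $\Phi$ is smooth near $I^m$ and that $\nabla\Phi$ has polynomial growth.

For large $R$, let $\pi$ be the projection of $\R$ onto $I_R=I\cap[-R,R]$, and put $L_R=\sup_{I_R^m}|\nabla\Phi|$. Define
\[
\Phi_R(z)=\Phi(\pi z_1,\dots,\pi z_m)+L_R\sum_i\dist(z_i,I_R),\qquad z\in\R^m .
\]
This function is Lipschitz. It satisfies \eqref{E:dcx} for $i\ne j$ because $\pi$ is nondecreasing, and for $i=j$ by the choice of $L_R$. Its mollifications belong to $\calD$ and converge to it uniformly, so $\E\Phi_R(V)\le\E\Phi_R(V')$. On $I^m$ we have $\Phi_R\to\Phi$, with a polynomial bound independent of $R$. Let $R\to\infty$.
\end{proof}

Thus the relation $\preceq$ can be tested on $\calD$. In particular it does not depend on the choice of $I$, and it is preserved under pointwise $L^2(\Omega)$ limits of fields.

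\section{Approximation procedure and the proofs of Theorems \ref{T:White} and \ref{T:Color}}\label{S:Approx}

In Steps 1 and 2, $g$ is a random coefficient and $v$ is the solution of
\begin{equation}\label{E:random}
v=J_{\mu,\psi}+\calI g(v).
\end{equation}
Step 3 compares an arbitrary It\^o field with the solution of a Lipschitz equation. Step 4 gives a stability estimate that does not involve the Lipschitz constant, and Step 5 combines the two.

\subsection{Step 1 (Regularization of the initial data and the coefficient)}

\begin{lemma}\label{L:Step1}
Let $g_j$ be random coefficients with a common Lipschitz constant, such that $g_j\to g$ pointwise and $|g_j(0)|\le C+|g(0)|$. Let $\mu_j$ be the restriction of $\mu$ to $\{|x|\le j\}$, and let $v_j$ solve \eqref{E:random} with data $(\mu_j,\psi)$ and coefficient $\one_{\{t>1/j\}}g_j$. Then $v_j\to v$ in $L^2(\Omega)$ at every point, and $\sup_j\|v_j\|_2$ is locally bounded on $(0,\infty)\times\R^d$.
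\end{lemma}

\begin{proof}
Lemma \ref{L:Basic}(3) bounds all the $\|v_j\|_2$ by one weight on $(0,T]\times\R^d$. By dominated convergence, $J_{\mu_j,\psi}\to J_{\mu,\psi}$, and $\one_{\{t>1/j\}}g_j(v)\to g(v)$ in $L^2(\Omega)$, at every point. Apply Lemma \ref{L:Stable}.
\end{proof}

After a time shift by $1/j$, the field $v_j$ solves an equation of the form \eqref{E:random} with the bounded deterministic initial function $J_{\mu_j,\psi}(1/j,\cdot)$. We will always choose $g_j(0)$ bounded, so that the next step applies to $v_j$.

\subsection{Step 2 (Reduction to a finite lattice)}

Assume that $\mu=\zeta(x)\ud x$ and that $\zeta$ and $g(0)$ are bounded. For $n\ge1$ let
\[
\Lambda_n=\{-n^2,\dots,n^2\}^d,\qquad Q_i=n^{-1}\big(i+[0,1)^d\big).
\]
Let $A$ be the generator of the walk on $\mathbb Z^d$ that jumps to each neighbor at rate $n^2/2$ and is killed on leaving $\Lambda_n$. Denote by $\zeta_i$ and $\psi_i$ the averages of $\zeta$ and $\psi$ over $Q_i$. The finite Lipschitz system
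\begin{equation}\label{E:lattice}
\ud Y_i=\big((AY)_i+\psi_i\big)\ud t+n^d\int_{Q_i}g(t,y,Y_i(t))\,M(\ud t,\ud y),\qquad Y_i(0)=\zeta_i,\quad i\in\Lambda_n,
\end{equation}
has a unique square-integrable solution. For $x\in Q_i$ and $y\in Q_j$ with $i,j\in\Lambda_n$, put
\[
v^n(t,x)=Y_i(t),\qquad K_n(t,x,y)=n^d(e^{tA})_{ij},
\]
and let both vanish elsewhere.

\begin{lemma}\label{L:Kernel}
We have $|K_n(t,x,\cdot)|_f^2\le C_d\,k(t)$. For fixed $t>0$ and $x$, the difference $K_n(t,x,\cdot)-G(t,x-\cdot)$ tends to zero both in $L^1(\R^d)$ and in $|\cdot|_f$.
\end{lemma}

\begin{proof}
Partition $\R^d$ into a grid of cubes $S$ of side $\sqrt t$, and set $[h]=t^{d/2}\sum_S\sup_S|h|$. Each $\one_S$ is bounded by $C_dt^{d/2}$ times a translate of $G(t/2,\cdot)$. Hence
\[
\|h\|_{L^1}\le[h],\qquad |h|_f\le C_d\sqrt{k(t)}\,[h].
\]
It suffices to show that $[K_n(t,x,\cdot)]\le C_d$ and $[K_n(t,x,\cdot)-G(t,x-\cdot)]\to0$.

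Let $\bar K_n\ge K_n$ be the kernel of the walk without killing. It is a product of $d$ factors of the form
\[
q_n(t,x,y)=\frac1{2\pi}\int_{-n\pi}^{n\pi}\cos\Big(\xi\,\frac{\lfloor nx\rfloor-\lfloor ny\rfloor}n\Big)\,e^{-n^2t(1-\cos(\xi/n))}\,\ud\xi .
\]
Since $1-\cos\theta\ge2\theta^2/\pi^2$ on $[-\pi,\pi]$, we have $q_n\le Ct^{-1/2}$, and $q_n$ converges uniformly in $y$ to the one-dimensional heat kernel. Also $q_n(t,x,\cdot)$ is a unimodal probability density with mode $x$. This is because the transition probabilities $e^{-r}I_{|j|}(r)$ of the simple walk, where $I_j$ is the modified Bessel function, decrease in $|j|$.

On a grid interval that neither contains $x$ nor is adjacent to the one containing $x$, the supremum of $q_n$ is at most its average over the neighboring interval closer to $x$. So $[q_n]\le1+3C$. For the same reason, the intervals at distance at least $r$ from $x$ contribute at most the mass of $q_n$ at distance at least $r-\sqrt t$. By Chebyshev's inequality this tends to zero as $r\to\infty$, uniformly in $n$. Both bounds pass to $\bar K_n$, and hence to $K_n$.

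It remains to see that $\bar K_n-K_n\to0$ locally uniformly in $y$. Let $p_n(x)$ be the probability that the walk started from the cell of $x$ leaves $\Lambda_n$ by time $t/2$. By Doob's inequality, $p_n\to0$ locally uniformly. Splitting the path at time $t/2$ and using reversibility, we get
\[
0\le(\bar K_n-K_n)(t,x,y)\le Ct^{-d/2}\big(p_n(x)+p_n(y)\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{L:Step2}
We have $v^n\to v$ in $L^2(\Omega)$ at every point, and $\sup_n\sup_{t\le T,\,x}\|v^n(t,x)\|_2<\infty$.
\end{lemma}

\begin{proof}
Variation of constants gives
\[
v^n(t,x)=J^n(t,x)+\int_0^t\!\!\int K_n(t-s,x,y)\,g(v^n)(s,y)\,M(\ud s,\ud y),
\]
where $J^n$ is $J_{\mu,\psi}$ with $K_n$ in place of $G$. By \eqref{E:BDG} and Lemma \ref{L:Kernel}, the function $a_n(t)=\sup_x\|v^n(t,x)\|_2^2$ satisfies $a_n(t)\le C+C\int_0^tk(t-s)a_n(s)\,\ud s$. Multiplying by $\exp(-\lambda t)$ with $\lambda$ large gives the uniform bound.

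Now write $v^n=H_n+\calI g(v^n)$, with
\[
H_n(t,x)=J^n(t,x)+\int_0^t\!\!\int\big(K_n(t-s,x,y)-G(t-s,x-y)\big)g(v^n)(s,y)\,M(\ud s,\ud y).
\]
By \eqref{E:BDG}, Lemma \ref{L:Kernel} and dominated convergence in $s$, we have $H_n\to J_{\mu,\psi}$ in $L^2(\Omega)$ at every point. Apply Lemma \ref{L:Stable}.
\end{proof}

\subsection{Step 3 (Comparison with a Lipschitz equation and proof of Theorem \ref{T:Color})}

For $t_0>0$ and an integer $N\ge1$, let $D=(t_0,\infty)\times[-N,N)^d$. Given Lipschitz functions $\kappa_{\rm in},\kappa_{\rm out}:\R\to[0,\infty)$, set
\begin{equation}\label{E:ref}
\kappa(t,x,a)=\kappa_{\rm in}(a)\one_D(t,x)+\kappa_{\rm out}(a)\one_{D^c}(t,x).
\end{equation}

\begin{proposition}\label{P:Hajek}
Let $U$ solve \eqref{E:random} with data $(\mu,\psi)$, coefficient \eqref{E:ref} and correlation $f$. Assume that the noise is white, or that $\kappa_{\rm in}$ and $\kappa_{\rm out}$ are convex. Let $v$ be any It\^o field with the same data, with integrand $\sigma$ and correlation $\tilde f$.
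\begin{enumerate}[(a)]
\item If $|\sigma|\le\kappa(v)$ and $\tilde f\le f$, then $v\preceq U$.
\item If $\sigma\ge\kappa(v)$ and $\tilde f\ge f$, then $U\preceq v$.
\end{enumerate}
If both noises are white, the condition $|\sigma|\ge\kappa(v)$ is enough in (b).
\end{proposition}

\begin{proof}
In case (a), let $\theta=\sigma/\kappa(v)$, with $0/0=0$. In case (b), let $\eta=\sigma-\kappa(v)$. These fields are predictable, $|\theta|\le1$, and $\eta$ is nonnegative and tame. We keep them fixed from now on. Then $v$ solves \eqref{E:random} with the random coefficient
\[
g(t,x,a)=\theta(t,x)\kappa(t,x,a)\ \text{ in (a)},\qquad
g(t,x,a)=\kappa(t,x,a)+\eta(t,x)\ \text{ in (b)}.
\]

Let $L$ be a Lipschitz constant of $\kappa$ in $a$, and let $\pi_j$ be the projection onto $[-j,j]$. Let $\kappa^j$ be the mollification in $a$, at scale $1/j$, of $\kappa(t,x,\pi_ja)+L|a-\pi_ja|$. It is nonnegative, smooth and $L$-Lipschitz, its second derivative has compact support, and it is convex if $\kappa$ is. Apply Lemma \ref{L:Step1} to $U$ with the coefficients $\kappa^j$, and to $v$ with
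\[
g_j=\theta\kappa^j\ \text{ in (a)},\qquad g_j=\kappa^j+(\eta\wedge j)\ \text{ in (b)}.
\]
Then apply Lemma \ref{L:Step2} to both approximations. It suffices to compare the two lattice systems \eqref{E:lattice} for fixed $j$ and $n$. They have the same initial value and the same drift.

Since $N$ is an integer, $\kappa^j(t,y,a)$ does not depend on $y\in Q_i$; call it $\kappa_i(t,a)$. The system for $U$ is therefore \eqref{E:SDE}, with
\[
\Gamma_{il}=n^{2d}\langle\one_{Q_i},\one_{Q_l}\rangle_f\ge0.
\]
This matrix is diagonal for white noise, so Assumption \ref{A:SDE} holds. The martingale part $Z$ of the system for $v$ satisfies
\[
\ud\langle Z_i,Z_l\rangle_t=n^{2d}\big\langle g_j(t,\cdot,Y_i)\one_{Q_i},\ g_j(t,\cdot,Y_l)\one_{Q_l}\big\rangle_{\tilde f}\,\ud t .
\]
This is at most $\Gamma_{il}\kappa_i(t,Y_i)\kappa_l(t,Y_l)\,\ud t$ in (a), and at least that in (b). Theorem \ref{T:SDE} gives the comparison over $\calD$. Let $n\to\infty$, then $j\to\infty$, and use Lemma \ref{L:Test}.

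For the last assertion, multiply the white noise of $v$ by the sign of $\sigma$, taken to be $1$ where $\sigma=0$. By L\'evy's characterization the result is again a white noise, and the integrand becomes $|\sigma|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Color}]
Extend $\kappa$ to $\R$ by $\kappa(\pi a)+L\dist(a,I)$, where $\pi$ is the projection onto $I$ and $L$ is the Lipschitz constant. The extension is convex, Lipschitz and nonnegative. Let $U$ be the solution with this coefficient and correlation $f_2$. Proposition \ref{P:Hajek} gives $u_2\preceq U\preceq u_1$.
\end{proof}

\subsection{Step 4 (A local $L^1$ estimate)}

For the rest of this section the noise is white. What matters in the next lemma is that $L$ does not appear in the conclusion.

\begin{lemma}\label{L:L1}
Let $N\ge4$, $t>t_0$ and $|x|\le N/2$. Let $z$ be an It\^o field with data $(\mu,\psi)$ whose integrand satisfies $|\sigma|\le L|z|$ on $D$. Suppose that $e(s,y):=\E|z(s,y)|\le J_\nu(s,y)$ for $s\le t$. Then
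\[
e(t,x)\le\int_{-N}^NG(t-t_0,x-y)\,e(t_0,y)\,\ud y+J_{0,|\psi|}(t,x)+\frac{C_t}{N}J_\nu(4t,x),
\]
where $C_t$ depends only on $t$.
\end{lemma}

\begin{proof}
The field $z$ solves \eqref{E:random} with $g(a)=a\sigma/z$ on $D$, where $0/0=0$, and $g(a)=\sigma$ off $D$. Let $g_j$ be obtained by truncating $\sigma$ at $\pm j$ off $D$, and take $1/j<t_0$. Consider the corresponding system \eqref{E:lattice}, in the original time variable.

If $Q_i\subset[-N,N)$ and $s>t_0$, then $\ud\langle Y_i\rangle_s\le nL^2Y_i^2\,\ud s$. In It\^o's formula for $(Y_i^2+h)^{1/2}$, the second-order term is thus at most $nL^2\sqrt h\,\ud s$. Letting $h\to0$, we see that $\E|Y_i(s)|$ is absolutely continuous, with
\[
\frac{\ud}{\ud s}\E|Y_i(s)|\le\sum_lA_{il}\,\E|Y_l(s)|+|\psi_i| .
\]
Let $\varphi\ge0$ be smooth with compact support in $[t_0,t]\times(-N,N)$. Multiply by $n^{-1}\varphi(s,i/n)$, sum by parts in $i$, and integrate by parts in $s$. Then let $n\to\infty$ and $j\to\infty$. Lemmas \ref{L:Step2} and \ref{L:Step1} give
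\begin{equation}\label{E:Kato}
\int(e\varphi)(t,y)\,\ud y\le\int(e\varphi)(t_0,y)\,\ud y+\int_{t_0}^t\!\!\int\Big[e\,\big(\partial_s+\tfrac12\partial_y^2\big)\varphi+|\psi|\varphi\Big]\ud y\,\ud s .
\end{equation}

Take $\varphi(s,y)=\chi(y)G(r,x-y)$, where $r=t+h-s$ and $0<h<t$. Here $\chi$ is a smooth function with values in $[0,1]$, equal to one on $[-N+1,N-1]$, supported in $(-N,N)$, and with $\chi',\chi''$ bounded by an absolute constant. On the support of $\chi'$ we have $|x-y|\ge N/4$. Since $G(r,x)=\sqrt2\,e^{-x^2/(4r)}G(2r,x)$ and $e^{-x^2/(4r)}\le4r/x^2$, it follows that
\[
\big|\big(\partial_s+\tfrac12\partial_y^2\big)\varphi\big|
\le C\Big(1+\frac{|x-y|}r\Big)G(r,x-y)\one_{\{|x-y|\ge N/4\}}
\le\frac{C_t}NG(2r,x-y).
\]
Because $t\le2r+s\le4t$, we also have
\[
\int G(2r,x-y)J_\nu(s,y)\,\ud y=J_\nu(2r+s,x)\le2J_\nu(4t,x).
\]
Insert these bounds into \eqref{E:Kato} and let $h\to0$, using the continuity of $e$.
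\end{proof}

\subsection{Step 5 (Proof of Theorem \ref{T:White} and Corollary \ref{C:Unique})}

The idea is to perturb $u_2$ until its integrand lies below a Lipschitz function that is itself below $|\rho_1|$. The Lipschitz constant will be huge, and Lemma \ref{L:L1} makes this harmless.

\begin{proof}[Proof of Theorem \ref{T:White}]
Fix points $(t_\ell,x_\ell)$, $1\le\ell\le m$, and $\Phi\in\calD$. Write $\Phi(v)$ for $\Phi(v(t_1,x_1),\dots,v(t_m,x_m))$. By Lemma \ref{L:Test} it suffices to prove $\E\Phi(u_2)\le\E\Phi(u_1)$.

Take $0<t_0<\min_\ell t_\ell$, an integer $N\ge4\vee2\max_\ell|x_\ell|$, $\epsilon\in(0,1/4)$ and $R>0$. Constants $C$ below do not depend on these four parameters. Let $\phi(a)=\alpha a+\beta$ and $\kappa$ be as in \eqref{E:Adm}. Choose $C_0$ with $\rho(a)\le C_0(1+|a|)$ on $I$, and put $\bar\kappa(a)=2C_0(1+|a|)$. Then $\rho\le\bar\kappa\circ\phi$ on $I$. Replacing $\kappa$ by $\kappa\wedge\bar\kappa$, we may assume that $\kappa\le\bar\kappa$. Define
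\[
\kappa^+=\kappa\one_D+\bar\kappa\one_{D^c},\qquad\kappa^-=\kappa\one_D .
\]

{\em The perturbation of $u_2$.} Let $c=(1-\epsilon)^2/(1+\epsilon)^2$, so that $\alpha\sqrt c\le1-\epsilon$. Set $\tilde u(t,x)=u_2(c^2t,cx)$. We have $G(c^2t,cx)=c^{-1}G(t,x)$, and $c^{-3/2}M(c^2\ud t,c\,\ud x)$ is a white noise in the time-changed filtration. Hence $\tilde u$ is an It\^o field with integrand $\sqrt c\,\rho_2(\tilde u)$ and data
\[
\mu_c(\cdot)=c^{-1}\mu(c\,\cdot),\qquad\psi_c=c^2\psi(c\,\cdot).
\]
Let
\[
\tau=\inf\Big\{t\ge t_0:\ \max_{|x|\le N}|\tilde u(t,x)|\ge R\Big\},
\]
and let $w$ be the It\^o field with data and integrand
\[
\mu'=\alpha\mu_c+\beta\,\ud x,\qquad\psi'=\alpha\psi_c,\qquad
\sigma=\alpha\sqrt c\,\rho_2(\tilde u)\one_{\{t\le\tau\}} .
\]
For $t\le\tau$ we have $w=\phi(\tilde u)$ and $|\sigma|\le(1-\epsilon)\rho(\tilde u)\le\bar\kappa(w)$. If in addition $(t,x)\in D$, then $|\tilde u(t,x)|\le R$, and \eqref{E:Adm} gives $|\sigma|\le\kappa(w)$. For $t>\tau$ we have $\sigma=0$. Thus $|\sigma|\le\kappa^+(w)$ everywhere.

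By continuity of $u_2$, $\tau\to\infty$ almost surely as $R\to\infty$. So, for fixed $\epsilon$, the It\^o isometry and dominated convergence show that $w-\phi(\tilde u)\to0$ in $L^2(\Omega)$ at each point. Together with the $L^2(\Omega)$-continuity of $u_2$, this gives
\begin{equation}\label{E:wclose}
\lim_{\epsilon\to0}\limsup_{R\to\infty}|\E\Phi(w)-\E\Phi(u_2)|=0.
\end{equation}

{\em The two Lipschitz equations.} Let $U^+$ be the solution with coefficient $\kappa^+$ and data $(\mu',\psi')$. Let $U^-$ be the solution with coefficient $\kappa^-$ and data $(\mu,\psi)$, driven by the same white noise. Since $|\rho_1(u_1)|\ge\kappa^-(u_1)$, Proposition \ref{P:Hajek} gives
\begin{equation}\label{E:sandwich}
\E\Phi(w)\le\E\Phi(U^+),\qquad\E\Phi(U^-)\le\E\Phi(u_1).
\end{equation}

The coefficients $\kappa^\pm$ agree on $D$, so Lemma \ref{L:L1} applies to $z=U^+-U^-$. Put $\nu=\ud x+|\mu|+|\mu_c|$. As $\kappa^\pm\le\bar\kappa$, Lemma \ref{L:Basic}(3) gives $\|U^\pm\|_2\le CJ_\nu$ up to time $\max_\ell t_\ell$. From \eqref{E:bridge} and $k(s)=(2\pi s)^{-1/2}$ we then get
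\[
\E|z(t_0,y)|\le|J_{\mu',\psi'}-J_{\mu,\psi}|(t_0,y)+Ct_0^{1/4}J_\nu(t_0,y).
\]
Because $J_{|\mu_c|}(t,x)=J_{|\mu|}(c^2t,cx)$, the numbers $J_\nu(t_\ell,x_\ell)$ and $J_\nu(4t_\ell,x_\ell)$ are bounded by $C$. Lemma \ref{L:L1} and the semigroup property therefore yield
\[
\E|z(t_\ell,x_\ell)|\le\max_{|y|\le N}|J_{\mu',\psi'}-J_{\mu,\psi}|(t_0,y)+J_{0,|\psi'-\psi|}(t_\ell,x_\ell)+C\big(t_0^{1/4}+N^{-1}\big).
\]
The first two terms on the right tend to zero as $\epsilon\to0$, uniformly in $R$. For the first, note that $J_{\mu',\psi'}(t_0,y)=\phi(J_{\mu,\psi}(c^2t_0,cy))$ and that $J_{\mu,\psi}$ is continuous. For the second, $\psi'$ stays bounded and converges to $\psi$ in $L^1_{\rm loc}$.

Since $\Phi$ is Lipschitz, this estimate combines with \eqref{E:wclose} and \eqref{E:sandwich} to give
\[
\E\Phi(u_2)\le\E\Phi(u_1)+C\big(t_0^{1/4}+N^{-1}\big).
\]
Let $t_0\to0$ and $N\to\infty$.
\end{proof}

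\begin{proof}[Proof of Corollary \ref{C:Unique}]
For two solutions $u$ and $u'$, Theorem \ref{T:White} gives $u\preceq u'$ and $u'\preceq u$. Let $h\in C_c^\infty(\R^m)$. For large $K$, both $\Psi(z)=K(z_1+\dots+z_m)^2$ and $\Psi+h$ are directionally convex. Subtracting the two resulting equalities gives $\E h(u)=\E h(u')$ for any $m$ space-time points. So the finite-dimensional distributions agree, and they determine the law of a continuous field.
\end{proof}

\section{Comparison principles for finite interacting diffusions}\label{S:SDE}

\subsection{Propagation of directional convexity}

\begin{proposition}\label{P:Prop}
Under Assumption \ref{A:SDE}, suppose that the $\kappa_i$ do not depend on $t$, and let $P_t$ be the semigroup of \eqref{E:SDE}. Then $P_t\calD\subset\calD$.
\end{proposition}

\begin{proof}
The coefficients of \eqref{E:SDE} have bounded derivatives of every positive order. Hence the solution is smooth in its initial value $x$, and its derivatives have moments of all orders that are bounded in $x$ and locally bounded in $t$; see \cite[Chapter 5]{F75}. So for $\Phi\in\calD$, the function $V(t,x)=P_t\Phi(x)$ is smooth in $x$, with derivatives of positive order that are continuous and bounded on $[0,T]\times\R^\Lambda$. It solves $\partial_tV=\calL V$, where $\calL$ is the generator. We must show that $H_{ij}=D_iD_jV\ge0$. As in \cite{CFG96}, we treat the noise and the drift separately.

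\medskip
{\bf\noindent Step 1.~} Suppose that $A=0$ and $b=0$. Write $\kappa_i$ for $\kappa_i(x_i)$, so that $\calL=\frac12\sum_{i,j}\Gamma_{ij}\kappa_i\kappa_jD_iD_j$. Differentiating the backward equation twice gives
\begin{equation}\label{E:Hess}
\partial_tH_{ij}=\calL^{ij}H_{ij}+\Gamma_{ij}\kappa_i'\kappa_j'H_{ij}+\one_{\{i=j\}}\,\kappa_i''\sum_l\Gamma_{il}\kappa_lH_{il},
\end{equation}
where
\[
\calL^{ij}=\calL+\sum_l\big(\Gamma_{il}\kappa_i'+\Gamma_{jl}\kappa_j'\big)\kappa_lD_l .
\]
The operator $\calL^{ij}$ generates a diffusion $\tilde X$ whose coefficients are smooth and of linear growth, so $\tilde X$ does not explode.

Suppose that a bounded $C^{1,2}$ function $H$ satisfies $\partial_tH\ge\calL^{ij}H+cH$, with $c$ bounded, and that $H(0,\cdot)\ge0$. Then
\[
\exp\Big(\int_0^sc(\tilde X_r)\,\ud r\Big)H(t-s,\tilde X_s),\qquad0\le s\le t,
\]
is a bounded local supermartingale with nonnegative terminal value. Hence $H\ge0$.

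For $i\ne j$, this applies to \eqref{E:Hess} with $c=\Gamma_{ij}\kappa_i'\kappa_j'$, and gives $H_{ij}\ge0$. For $i=j$, take the bounded function $c=\Gamma_{ii}\big((\kappa_i')^2+\kappa_i\kappa_i''\big)$. The remaining term in \eqref{E:Hess} is
\begin{equation}\label{E:source}
\kappa_i''\sum_{l\ne i}\Gamma_{il}\kappa_lH_{il}.
\end{equation}
It vanishes if $\Gamma$ is diagonal, and by the case $i\ne j$ it is nonnegative if $\kappa_i$ is convex. So $H_{ii}\ge0$ as well.

\medskip
{\bf\noindent Step 2.~} In general, let $T_tx=e^{tA}x+\int_0^te^{sA}b\,\ud s$. The entries of $e^{tA}$ are nonnegative, so composition with $T_t$ preserves $\calD$. Let $h=t/n$. Let $X^h$ start from $x$, follow the driftless equation on each interval $[jh,(j+1)h)$, and jump by the map $T_h$ at the end of the interval. By Step 1, the function $x\mapsto\E\Phi(X^h(t))$ belongs to $\calD$.

With $\underline s=h\lfloor s/h\rfloor$, we have
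\[
X^h(s)=T_{\underline s}\,x+\int_0^se^{(\underline s-\underline r)A}\,\mathrm{diag}\big(\kappa_i(X^h_i(r))\big)\,\ud B(r).
\]
The process $X$ satisfies the same equation with $s,r$ in place of $\underline s,\underline r$. By Gronwall's lemma, $X^h(t)\to X(t)$ in $L^2(\Omega)$ as $n\to\infty$. Hence $P_t\Phi$ is a pointwise limit of functions that satisfy \eqref{E:dcx}.
\end{proof}

\begin{remark}\label{R:Gap}
Without Assumption \ref{A:SDE}(iv), the term \eqref{E:source} can be negative and directional convexity can be lost. For example, if $A=0$, $b=0$ and $\Phi(x)=x_1x_2$, then
\[
P_t\Phi(x)=x_1x_2+t\,\Gamma_{12}\kappa_1(x_1)\kappa_2(x_2)+o(t).
\]
For small $t$ this is not convex in $x_1$ if $\Gamma_{12}\kappa_2(x_2)>0$ and $\kappa_1$ is not convex. In \cite[Section 4.3, Step 2]{CK20}, inequality \eqref{E:dcx} is applied pathwise to four solutions started from the four points of \eqref{E:dcx}. When $i=j$ these solutions remain ordered, but the sum of the outer two need not equal the sum of the inner two. So \eqref{E:dcx} does not apply to them.
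\end{remark}

\subsection{Proof of Theorem \ref{T:SDE}}

By adding dummy variables to $\Phi$, we may assume that the $\kappa_i$ are constant in time on each interval $(t_{j-1},t_j)$, where $t_0=0$. Let $P^{(j)}$ be the corresponding semigroup. Put $\Phi_m=\Phi$ and $x^0=X(0)$. For $j=m,\dots,1$, define
\begin{align*}
V_j(s,x^1,\dots,x^{j-1},y)&=\big[P^{(j)}_{t_j-s}\Phi_j(x^1,\dots,x^{j-1},\cdot)\big](y),\\
\Phi_{j-1}(x^1,\dots,x^{j-1})&=V_j(t_{j-1},x^1,\dots,x^{j-1},x^{j-1}).
\end{align*}
By the Markov property, $\Phi_0=\E\Phi(X(t_1),\dots,X(t_m))$.

Suppose that $\Phi_j\in\calD$. Regard $x^1,\dots,x^{j-1}$ as additional coordinates of \eqref{E:SDE}, for which $\kappa$, $b$ and the rows and columns of $A$ and $\Gamma$ are zero. The enlarged system satisfies Assumption \ref{A:SDE}. By Proposition \ref{P:Prop}, $V_j(s,\cdot)$ belongs to $\calD$ as a function of all its variables jointly. Identifying two groups of variables preserves $\calD$, by the chain rule. So $\Phi_{j-1}\in\calD$, and by induction this holds for all $j$.

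Apply It\^o's formula to $V_j(s,Y(t_1),\dots,Y(t_{j-1}),Y(s))$ on $[t_{j-1},t_j]$. The stochastic integral is a martingale because the first derivatives are bounded. By the backward equation, the finite variation part is
\[
\frac12\sum_{i,l}\frac{\partial^2V_j}{\partial y_i\partial y_l}\,\Big(\ud\langle Z_i,Z_l\rangle_s-\Gamma_{il}\kappa_i(s,Y_i)\kappa_l(s,Y_l)\,\ud s\Big).
\]
This is nonpositive under \eqref{E:bracket}. Therefore
\[
\E\Phi_j(Y(t_1),\dots,Y(t_j))\le\E\Phi_{j-1}(Y(t_1),\dots,Y(t_{j-1})).
\]
Chaining these inequalities proves the first assertion. If \eqref{E:bracket} is reversed, each of them is reversed. \qed

\section{Examples, counterexamples and an application}\label{S:Ex}

\subsection{Admissible coefficients (Proof of Proposition \ref{P:Adm})}

Fix $\epsilon$ and $R$, and write $I_R=I\cap[-R,R]$.

\medskip
{\bf\noindent Case (i).~} Let $\phi$ be the identity and $\kappa(a)=\rho(\pi a)\chi(a)$. Here $\pi$ is the projection onto $I$, and $\chi$ is a compactly supported Lipschitz function with values in $[0,1]$ that equals one on $[-R,R]$.

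\medskip
{\bf\noindent Case (ii).~} Extend $\rho$ by zero to the left of $I$, and take
\[
\phi(a)=a+\epsilon,\qquad\kappa(a)=\frac1\epsilon\int_{a-\epsilon}^a\rho(b\wedge R)\,\ud b .
\]
The integrand is bounded, so $\kappa$ is Lipschitz. By monotonicity, $\kappa\le\rho$, and $\kappa(a+\epsilon)\ge\rho(a)$ for $a\le R$.

\medskip
{\bf\noindent Case (iii).~} Fix an interior point $o$ of $I$ and let $\phi(a)=a+\eta(o-a)$. We claim that for small $\eta>0$,
\begin{equation}\label{E:shift}
\sqrt{1-\epsilon}\,\rho(a)\le\rho(\phi(a))\qquad\text{for all }a\in I_R.
\end{equation}
A point $a$ close to a finite endpoint $a_*$ lies between $a_*$ and $\phi(a)$. So by \eqref{E:endpoint} there is $r>0$ such that \eqref{E:shift} holds within distance $r$ of the endpoints, for all small $\eta$. The rest of $I_R$ lies in a compact subset of the interior of $I$, where \eqref{E:shift} follows from positivity and uniform continuity.

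Fix such an $\eta$ with $\eta(1+|o|)\le\epsilon$. The Lipschitz functions $\kappa_n(a)=\inf_{b\in I}\{\rho(b)+n|a-b|\}$ increase to $\rho$ locally uniformly on $I$. On the compact set $\phi(I_R)$, which lies in the interior of $I$, the function $\rho$ is bounded away from zero. Hence $\kappa_n\ge\sqrt{1-\epsilon}\,\rho$ on $\phi(I_R)$ for large $n$, and \eqref{E:Adm} holds with $\kappa=\kappa_n$. \qed

\medskip
Together with Corollary \ref{C:Unique}, case (iii) gives (E-4). The test functions in (E-1) and (E-2) are directionally convex. For (E-3), use $\Phi(z)=\exp(-\lambda\sum_\ell z_\ell)$ on $[0,\infty)^m$ and let $\lambda\to\infty$.

\subsection{Counterexamples (Proof of Theorem \ref{T:Counter})}

Let $f$ be a continuous function, so that $f\le f(0)$. Then $M(\ud s,\ud y)=\ud B_y(s)\,\ud y$, where the $B_y$ are Brownian motions with $\langle B_x,B_y\rangle_t=tf(x-y)$. Let $\rho$ be Lipschitz on $[0,\infty)$ with $\rho(0)=0$, extended by zero to the left. Let $\zeta\ge0$ be bounded and Lipschitz. The solutions below are then nonnegative \cite{CH19}. For each $x$, let $X(\cdot,x)$ solve
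\[
\ud X(t,x)=\rho(X(t,x))\,\ud B_x(t),\qquad X(0,x)=\zeta(x).
\]
The next lemma says that the Laplacian is negligible when the noise is strong and the time is short.

\begin{lemma}\label{L:Strong}
Let $u^\lambda$ solve \eqref{E:SHE} with $\psi=0$, initial function $\zeta$, coefficient $\lambda\rho$ and correlation $f$; equivalently in law, with coefficient $\rho$ and correlation $\lambda^2f$. Then
\[
\lim_{\lambda\to\infty}\E\big[u^\lambda(t/\lambda^2,0)\,u^\lambda(t/\lambda^2,x_0)\big]=\zeta(0)\zeta(x_0)+f(x_0)\,\Theta,
\]
where
\[
\Theta=\int_0^t\E\big[\rho(X(s,0))\rho(X(s,x_0))\big]\,\ud s .
\]
\end{lemma}

\begin{proof}
Put $G_\lambda(t,x)=G(t/\lambda^2,x)$. The field $u^\lambda(t/\lambda^2,x)$ has the law of the solution to
\[
U(t,x)=(G_\lambda(t,\cdot)*\zeta)(x)+\int_0^t\!\!\int G_\lambda(t-s,x-y)\rho(U(s,y))M(\ud s,\ud y).
\]
Since $f$ is bounded, the second moments of $U$ and $X$ are bounded on $[0,T]\times\R^d$, uniformly in $\lambda$.

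The quadratic variation of $aB_y-a'B_x$ has rate
\[
f(0)(a-a')^2+2aa'\big(f(0)-f(x-y)\big).
\]
With $\omega(y)=|y|^2+f(0)-f(y)$, Gronwall's lemma gives $\|X(s,y)-X(s,x)\|_2^2\le C\omega(x-y)$. Now use the It\^o isometry, Jensen's inequality for the probability density $G_\lambda(t-s,x-\cdot)$, and the same rate with $a=\rho(U(s,y))$ and $a'=\rho(X(s,x))$. For $e(t)=\sup_x\|U(t,x)-X(t,x)\|_2^2$ we obtain
\[
e(t)\le C\sup_{r\le T}\int G_\lambda(r,y)\omega(y)\,\ud y+C\int_0^te(s)\,\ud s .
\]
Hence $e(t)\to0$ as $\lambda\to\infty$. Finally, $\E[X(t,0)X(t,x_0)]=\zeta(0)\zeta(x_0)+f(x_0)\Theta$.
\end{proof}

It therefore suffices to violate the comparison for the limit in Lemma \ref{L:Strong}.

\medskip
{\bf\noindent Proof of (1).~} We may assume that $f(0)=1$. Choose $x_0\ne0$ with $f(x_0)>0$, and a smooth, positive, bounded Lipschitz function $\zeta$ with $\zeta(0)=1/2$ and $\zeta(x_0)=3/2$. Let $q(a)=\max\{a(1-a),0\}$ and
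\[
\rho^{(K)}(a)=Kq(a)+q(a-1),\qquad K\ge1.
\]
Let $\Theta_K$ be the corresponding value of $\Theta$ at $t=1$. Clearly $\Theta_1>0$.

Since $\rho^{(K)}$ vanishes at $0$, $1$ and $2$, we have $X(s,0)\in[0,1]$ and $X(s,x_0)\in[1,2]$. Thus $\rho^{(K)}(X(s,x_0))\le1/4$, and $X(s,0)$ has the law of $Y(K^2s)$, where $\ud Y=q(Y)\,\ud B$ and $Y(0)=1/2$. Put $p(r)=\E q(Y(r))$. Then
\[
\int_0^\infty p(r)^2\,\ud r\le\sup_r\mathrm{Var}\,Y(r)\le\frac14.
\]
By the Cauchy--Schwarz inequality, for every $r_0>0$,
\[
4\Theta_K\le\frac1K\int_0^{K^2}p(r)\,\ud r\le\frac{r_0}K+\Big(\int_{r_0}^\infty p(r)^2\,\ud r\Big)^{1/2}.
\]
So $\Theta_K\to0$, and we can fix $K>1$ with $\Theta_K<\Theta_1$. For large $\lambda$, Lemma \ref{L:Strong} gives \eqref{E:Counter} at time $\lambda^{-2}$, with $\rho_1=\lambda\rho^{(K)}$ and $\rho_2=\lambda\rho^{(1)}$. \qed

\medskip
{\bf\noindent Proof of (2).~} Since $\rho$ is not convex, it exceeds its chord $\ell$ somewhere on some interval $[a_1,a_2]$. For small $b>0$, the function $\rho(y)-\ell(y)+b(y-a_1)(y-a_2)$ has a positive maximum on $[a_1,a_2]$, attained at an interior point $a$. Then $\rho(a)>0$, and there are constants $p$ and $C$ such that
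\[
\rho(y)\le\rho(a)+p(y-a)-b(y-a)^2+C|y-a|^3\qquad\text{for all }y.
\]
Let $\ud Y=\rho(Y)\,\ud W$ with $Y(0)=a$, where $W$ is a standard Brownian motion. We get $\E\rho(Y(s))\le\rho(a)-b\rho(a)^2s+o(s)$. So for some $t>0$,
\begin{equation}\label{E:drop}
\int_0^t\big(\E\rho(Y(s))\big)^2\ud s<t\rho(a)^2 .
\end{equation}

Let $f_0$ be a smooth, compactly supported correlation with $f_0(0)=1$, and choose $x_0$ outside its support. Take $\zeta\equiv a$, $f_1=\epsilon+f_0$ and $f_2\equiv\epsilon$. Then $f_1\ge f_2$ and $f_1(x_0)=f_2(x_0)=\epsilon$. In terms of independent standard Brownian motions $W_0,W_1,W_2$, the pair $(B_0,B_{x_0})$ has the law of
\[
(W_1+\sqrt\epsilon\,W_0,\ W_2+\sqrt\epsilon\,W_0)\ \text{ for }f_1,\qquad
(\sqrt\epsilon\,W_0,\ \sqrt\epsilon\,W_0)\ \text{ for }f_2 .
\]
As $\epsilon\to0$, the solutions $X$ converge in $L^2(\Omega)$ by Gronwall's lemma. So $\Theta$ tends to the left side of \eqref{E:drop} for $f_1$, and to the right side for $f_2$. Fix $\epsilon$ for which the first value of $\Theta$ is smaller than the second. For large $\lambda$, Lemma \ref{L:Strong} gives \eqref{E:Counter} at time $t/\lambda^2$ for the correlations $\lambda^2f_1\ge\lambda^2f_2$. \qed

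\begin{remark}
The Slepian inequality stated in \cite[Corollary 1.7]{CK20} fails even for the convex coefficient $\rho(u)=u$. Take initial value $1$, $f_1(x)=e^{-|x|^2}$ and $f_2(x)=e^{-2|x|^2}$. At a single point it would say that $u_1(t,0)$ is stochastically smaller than $u_2(t,0)$. Both have mean one, so they would have the same law. But by the Feynman--Kac formula their second moments are $\E\exp\int_0^tf_i(\sqrt2\,W_s)\,\ud s$, with $W$ a Brownian motion in $\R^d$, and these differ.
\end{remark}

\subsection{The equation of Burdzy, Mueller and Perkins}

Let $C_{rap}^+$ be the space of nonnegative continuous functions on $\R$ that decay faster than every exponential.

\begin{theorem}
Let $0<\gamma\le1$, $u_0\in C_{rap}^+$ and $0\le\psi\in C_c^1(\R)$. Then the equation
\[
\frac{\partial u}{\partial t}=\frac12\Delta u+u^\gamma\dot W+\psi,\qquad u(0,\cdot)=u_0,
\]
driven by space-time white noise, has a $C_{rap}^+$-valued weak solution, and its law is unique.
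\end{theorem}

\begin{proof}
Existence is \cite[Theorem 1]{BMP10}. By Remark \ref{R:Ctem}, every such solution is a solution in the sense of Definition \ref{D:Solution}, with $I=[0,\infty)$. The coefficient is admissible by Proposition \ref{P:Adm}(ii), so Corollary \ref{C:Unique} applies.
\end{proof}

For $\gamma<1/2$, $u_0=0$ and $\psi\not\equiv0$, there are two distinct solutions driven by the same noise \cite[Theorem 2]{BMP10}. The theorem shows that they nevertheless have the same law.

\end{document}
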